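# Choiceless Polynomial Time on Bounded Colour Classes

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine the colour class sizes for which Choiceless Polynomial Time with counting (CPT) captures polynomial time. On graphs it does so exactly up to size 7. Once ternary relations are allowed, it does so exactly up to size 3.

We also classify the groups. CPT captures polynomial time on all structures whose colour classes have automorphism group $\Gamma$ if and only if every Sylow subgroup of $\Gamma$ is abelian. The positive direction was known for abelian groups and, under restrictions on the arity, for dihedral groups.

The proofs use the Deep Weisfeiler Leman view of choiceless computation. In all positive cases we obtain a canonisation, and in all negative cases an exponential lower bound.

## 1 Introduction

A structure is *$q$-bounded* if it comes with a linearly ordered partition into colour classes of at most $q$ elements. Permutation group algorithms canonise such structures in polynomial time [2, 7]. These algorithms choose generators freely, which a logic cannot do. Bounded colour classes have therefore become a standard test for Choiceless Polynomial Time with counting (CPT) [3], and they raise two questions.

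**Question A.** *Up to which $q$ does CPT capture polynomial time on $q$-bounded graphs, and on $q$-bounded structures of higher arity?*

**Question B.** *Which automorphism groups of the colour classes can CPT handle?*

We answer both. We first describe where the positive results come from, and then where they must stop.

### From Abelian Groups to Abelian Sylow Subgroups

Fixed-point logic with counting fails on graphs of very small colour class size, by the construction of Cai, Fürer and Immerman [5]. Dawar, Richerby and Rossman [6] showed that CPT decides this example over ordered base graphs. Abu Zaid, Grädel, Grohe and Pakusa [1] went on to canonise all $q$-bounded structures with abelian colour groups, which includes the case $q=2$. Lichter and Schweitzer [12] reached the first non-abelian groups. They canonise graphs with dihedral or cyclic colour groups, and ternary structures with odd dihedral or cyclic colour groups. Their method fixes the reflections in a part of the structure so that this part becomes abelian.

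**Example 1.** Suppose that all colour groups are $S_3$ and that the constraints tie together the orientations of the classes. Orienting one class then orients all of them, and what remains is a linear system over $\mathbb F_3$. Only two orientations have to be tried.

We generalise this to a test for arbitrary groups: fix a labelling modulo the centraliser of a chief factor, and solve the abelian system that remains. For groups with abelian Sylow subgroups, or *A-groups*, these tests turn out to be complete.

The proof is guided by two ideas from universal algebra: A-groups generate residually small varieties [13], and relations can be decomposed into critical ones [11]. We use neither result formally. Tests that fix one value and then solve a relaxation are known in constraint satisfaction as singleton algorithms. Zhuk [15] showed that one such algorithm solves all tractable problems with at most 7 values per variable, and that it fails on a template derived from the dihedral group of order 8. Our threshold measures something else, since a class of size 7 has up to $7!$ labellings.

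### Symmetry, Supports, and Deep Weisfeiler Leman

Grohe, Schweitzer and Wiebking [8] showed that CPT is equivalent to *Deep Weisfeiler Leman* (DeepWL). A DeepWL-algorithm builds new objects by forming pairs and contracting classes, and it bases all decisions on an ordered algebraic summary of the current structure. Our algorithms follow this pattern: group tables serve as the summary, and the unordered objects arise from tuples and orbits. The same pattern gives a short route to lower bounds. It suffices to find a relation between two structures that survives both operations and is invisible in the summary.

A recent preprint of OpenAI [14] proves that CPT does not capture polynomial time. It uses Heisenberg groups over $\mathbb F_3$, of order up to $3^9$, placed on a three-dimensional grid. Commutators force every object with a small orbit to have a small support. The inputs consist of blocks of bounded size that are fixed by the symmetry group, so we regard the failure of CPT for *some* large $q$ as implicit in that work. We take the three-dimensional geometry and the commutator argument from it. Our construction needs only two non-commuting elements of a Sylow subgroup, for any prime, and it has a version with very small classes. The pebble games on hereditarily finite sets used in [6, 14] are replaced by an induction over DeepWL operations.

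### Main Results

The first result answers Question A.

**Theorem** (Theorem 21). *Let $r\ge2$. CPT captures polynomial time on the $q$-bounded structures of every vocabulary of arity at most $r$ if and only if $q\le3$, or $r=2$ and $q\le7$. For $q=8$ it already fails on graphs.*

The second answers Question B.

**Theorem** (Theorem 22). *Let $\Gamma$ be a permutation group. CPT captures polynomial time on the $\Gamma$-coloured structures of every vocabulary if and only if $\Gamma$ is an A-group.*

A-groups include all groups of cube-free order, as well as non-solvable groups such as $A_5$. Our canonisation works uniformly for all of them, even without a bound on the class size, provided that the admissible labellings of each class are listed (Theorem 11). On the negative side, DeepWL needs time $2^{\Omega(N^{1/3})}$ on 8-bounded graphs with $N$ vertices (Corollary 23).

Section 2 fixes notation and Section 3 contains the group theory. Section 4 is the core of the upper bound, and Section 5 derives the canonisations. Section 6 develops the lower bound, and Section 7 completes the classification. Proofs not given in the main text are in the appendix.

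## 2 Preliminaries

### Coloured Structures

All structures and groups are finite, and $[q]=\{1,\dots,q\}$. A *coloured structure* has a total preorder $\preceq$ among its relations. The equivalence classes $V_1\prec\dots\prec V_m$ are its *colour classes*. The *colour group* of $V_i$ is the automorphism group of the substructure induced on $V_i$. For $\Gamma\le S_q$, a structure is *$\Gamma$-coloured* if all its colour groups are permutation isomorphic to $\Gamma$.

The *incidence structure* $I(A)$ has a vertex for every point of $A$ and for every tuple of every relation other than $\preceq$. For each position, a binary relation joins a tuple to its entry in that position. Tuples are coloured by their relation symbol and the classes of their entries. Forgetting positions and directions gives the *incidence graph*. The structure $A$ is first-order interpretable in $I(A)$.

### CPT and DeepWL

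CPT computes with hereditarily finite sets over the input, under polynomial bounds [3]. It can form tuples of bounded length, orbits, and connected components. By the Immerman–Vardi theorem [9], it can run any polynomial-time algorithm on *ordered data*, meaning objects that contain no atoms. CPT *canonises* a class if some term maps each member to an isomorphic structure whose universe is a set of numbers. It then defines isomorphism and captures polynomial time on that class.

A DeepWL-algorithm [8] is a Turing machine with a hidden binary structure $B$, the *cloud*, which is initially the input. Pairs of vertices carry their stable 2-dimensional Weisfeiler–Leman colours. The colours are named canonically by their refinement histories. The machine reads only the *algebraic sketch*, which lists the colours, the relations containing each colour, and the intersection numbers. It has four instructions, where $X$ is a relation or a colour.

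- $\mathtt{addPair}(X)$ adds a vertex for every pair in $X$ and joins it to its two entries.
- $\mathtt{contract}(X)$ contracts the strongly connected components of $X$. Two resulting vertices are related if some of their members were.
- $\mathtt{create}$ adds a union of colours as a relation.
- $\mathtt{forget}$ removes a relation.

New vertices are marked by a new relation. The running time bounds the size of the cloud, and automorphisms of the input act on every cloud of the run.

**Theorem 2** ([8, Theorem 21]). *A property of binary structures is CPT-definable if and only if a polynomial-time DeepWL-algorithm decides it.*

### Groups and Torsors

Subgroups, quotients and direct products of A-groups are A-groups. We need the following consequence of the transfer.

**Lemma 3** ([10, Theorem 5.3]). *If a group $C$ has abelian Sylow $p$-subgroups, then $p$ does not divide $|[C,C]\cap Z(C)|$.*

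A *$\Gamma$-torsor* is a non-empty set $D$ with a regular left action of $\Gamma$. For $N\trianglelefteq\Gamma$, the set $D/N$ of $N$-orbits is a $\Gamma/N$-torsor. A *coset* in $D$ is an orbit of a subgroup. That subgroup is the setwise stabiliser of the coset. An intersection of cosets is a coset or empty.

## 3 Tame Groups

A group $\Gamma$ is *$p$-pure* with *core* $P$ if $P\neq1$ is an abelian normal $p$-subgroup that equals the centraliser in $\Gamma$ of every chief factor of $\Gamma$ inside $P$. It is *pure* if it is $p$-pure for some prime $p$. Examples are $S_3$, $A_4$ and non-trivial abelian $p$-groups.

A group is *monolithic* if it has exactly one minimal normal subgroup. It *splits* if it has distinct minimal normal subgroups $M_1,M_2$ such that $M_1M_2$ contains no third one. A group is *tame* if each of its non-trivial quotients is pure, is monolithic, or splits. Quotients of tame groups are tame.

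**Lemma 4.** *Let $\Gamma$ be $p$-pure with core $P$. Every normal subgroup $N$ either contains $P$ or is properly contained in $P$. In the second case $\Gamma/N$ is $p$-pure with core $P/N$. Both $p$ and $P$ are determined by $\Gamma$.*

**Lemma 5.** *Suppose that $\Gamma\ne1$ does not split and is not monolithic with a non-abelian minimal normal subgroup. Then its minimal normal subgroups are abelian $p$-groups for a single prime $p$, and they are pairwise $\Gamma$-isomorphic. If moreover the Sylow $p$-subgroups of $\Gamma$ are abelian, then $\Gamma$ is $p$-pure.*

**Lemma 6.** *All A-groups are tame, and so are all transitive permutation groups of degree at most 7.*

## 4 Torsor Systems

A *system* consists of an ordered set of variables and an ordered list of arcs $e=(u,v)$ between them. Each variable $v$ has a group $\Gamma_v$, given as an ordered multiplication table, and a $\Gamma_v$-torsor $D_v$, which is unordered. Each arc has a homomorphism $\pi_e\colon\Gamma_u\to\Gamma_v$ and a map $f_e\colon D_u\to D_v$ with $f_e(gx)=\pi_e(g)f_e(x)$.

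A *solution* is a family of elements $x_v\in D_v$ with $f_e(x_u)=x_v$ for all arcs. If solutions exist, they form an orbit of the group $\{(g_v)_v\mid \pi_e(g_u)=g_v\text{ for all }e\}$. Their values at any one variable therefore form a coset.

The abelian case is essentially due to [1]. The appendix gives a short proof by decision diagrams.

**Lemma 7.** *CPT decides solvability of systems whose groups are abelian $p$-groups for a common prime $p$.*

### Guards and Stability

A system is *surjective* if all $\pi_e$ are onto. A *guard* of a surjective system is a triple $w=(v,C,p)$ of one of two kinds.

- The number $p$ is a prime, and $C$ is the centraliser in $\Gamma_v$ of a chief factor that is a $p$-group. Then $L_w$ denotes the smallest normal subgroup of $C$ whose quotient is an abelian $p$-group.
- We have $p=0$, and $C\trianglelefteq\Gamma_v$ is such that $\Gamma_v/C$ is monolithic but not pure. Then $L_w:=C$.

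In both cases $L_w\trianglelefteq\Gamma_v$. For an arc $e=(u,v)$, the triple $w'=(u,\pi_e^{-1}(C),p)$ is again a guard, and $\pi_e(L_{w'})=L_w$. Hence $f_e$ induces a map $D_u/L_{w'}\to D_v/L_w$. The *test system* has the guards as variables, the sets $D_v/L_w$ as torsors, and these maps as arcs.

An orbit $h\in D_v/C$ *survives* at $w$ if the connected component of $w$ in the test system has a solution whose value at $w$ is contained in $h$. A system is *stable* if it is surjective and every orbit survives at every guard.

**Lemma 8.** *There is a CPT-term with the following behaviour on systems of A-groups. It either reports correctly that there is no solution, or restricts the torsors to cosets that form a stable system with the same solutions. For every $b$, there is also such a term for systems of arbitrary groups of order at most $b$.*

Different guards are tested independently, so their partial solutions need not fit together. The next theorem shows that for tame groups they can be made to fit.

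**Theorem 9.** *Every stable system of tame groups has a solution.*

*Proof.* A *node* is a pair $(v,N)$ with $N\trianglelefteq\Gamma_v$. Its *group* is $\Gamma_v/N$, and its *quotients* are the nodes $(v,N')$ with $N\le N'\trianglelefteq\Gamma_v$. An arc $e=(u,v)$ *links* $(u,\pi_e^{-1}(N))$ and $(v,N)$. Linked nodes have isomorphic groups, and $f_e$ induces a bijection between their sets of orbits. A node and one of its quotients, say $(v,N)$ and $(v,N')$, are *related* if their groups are pure with cores $C/N$ and $C/N'$ for the same $C$.

A *section* is a set $\mathcal N$ of nodes together with values $s(v,N)\in D_v/N$ such that the following hold.

1. Every quotient $(v,N')$ of a node $(v,N)\in\mathcal N$ is in $\mathcal N$, and $s(v,N)\subseteq s(v,N')$.
2. Of two linked nodes, both or neither are in $\mathcal N$, and their values correspond.
3. Of two related nodes, both or neither are in $\mathcal N$.

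The nodes with trivial group form a section. Take a section that cannot be extended. If it contains all nodes, then the values $s(v,1)$ form a solution: for $e=(u,v)$, apply (1) and (2) to the nodes $(u,1)$, $(u,\ker\pi_e)$ and $(v,1)$.

Otherwise, let $z=(v,N)$ be a missing node whose group has least order. Let $Z$ be the set of nodes reachable from $z$ through linked or related nodes. By (2) and (3), $Z$ is disjoint from $\mathcal N$. We extend the section to $Z$, which gives a contradiction. Condition (3) will hold by the definition of $Z$.

*Case 1: the group of $z$ is $p$-pure with core $C/N$.* Every $z'=(v',N')\in Z$ has a $p$-pure group, with core $C'/N'$ say. Then $w(z'):=(v',C',p)$ is a guard, and $L_{w(z')}\le N'$. Related nodes give the same guard and linked nodes give adjacent guards, so all these guards lie in one component of the test system.

The nodes $(v',C')$ have groups isomorphic to $\Gamma_v/C$, so they are in $\mathcal N$ by minimality. By stability, the component has a solution $y$ with $y_{w(z)}\subseteq s(v,C)$. Both $y$ and $s$ respect the arcs. Following a path in $Z$ therefore gives $y_{w(z')}\subseteq s(v',C')$ for all $z'\in Z$.

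Let $s(z')$ be the $N'$-orbit containing $y_{w(z')}$. These values respect links. By Lemma 4, every quotient of $z'$ is either related to $z'$ or a quotient of $(v',C')$. So (1) holds as well.

*Case 2: the group of $z$ is monolithic but not pure.* Now $Z$ is generated by links alone, and the triples $(v',N',0)$ with $(v',N')\in Z$ are guards in one component. Let $P'/N'$ be the minimal normal subgroup at $(v',N')$, and let $P/N$ be the one at $z$. All nodes $(v',P')$ are in $\mathcal N$ by minimality.

Choose an $N$-orbit inside $s(v,P)$. It survives, which gives values on $Z$ that respect links. Following paths shows that $s(v',N')\subseteq s(v',P')$. Every proper quotient of $(v',N')$ is a quotient of $(v',P')$, so (1) holds.

*Case 3: the group of $z$ splits and is not pure.* Again $Z$ is generated by links, and all proper quotients of nodes in $Z$ are in $\mathcal N$. Fix $z'\in Z$, with group $\Gamma$ and torsor $D$. For each normal subgroup $M\ne1$ of $\Gamma$ the section provides an orbit $x_M\in D/M$, and these orbits are compatible with inclusions. We claim that exactly one $x\in D$ lies in all of them.

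Let $M_1,M_2$ witness that $\Gamma$ splits. The orbits $x_{M_1}$ and $x_{M_2}$ lie in one $M_1M_2$-orbit, and $M_1\cap M_2=1$. So they meet in exactly one point $x$. Let $M_3$ be another minimal normal subgroup. It is not contained in $M_1M_2$, so the product $M_1M_2M_3$ is direct and $M_1M_3\cap M_2M_3=M_3$. The orbits $x_{M_3}$ and $M_3x$ both lie in $x_{M_1M_3}\cap x_{M_2M_3}$, and this intersection is a single $M_3$-orbit. Thus $x\in x_{M_3}$. Every $M\neq1$ contains a minimal normal subgroup, so the claim follows.

Set $s(z'):=x$. Then (1) holds, and (2) follows from the uniqueness of $x$. ∎

Lemmas 6 and 8 and Theorem 9 give the following.

**Corollary 10.** *CPT decides solvability of systems of A-groups.*

## 5 Canonisation

A *framed structure* is a coloured structure together with a non-empty set $F_i$ of bijections $V_i\to[|V_i|]$ for each class. We require that $F_i$ is an orbit, under composition, of a permutation group $\Gamma_i$ on $[|V_i|]$. The *frames* in $F_i$ are listed in the input, and isomorphisms must preserve them. The group $\Gamma_i=\{f'f^{-1}\mid f,f'\in F_i\}$ is ordered data.

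On a $q$-bounded structure, CPT can define frames: take the bijections that give the lexicographically least image of the substructure induced on $V_i$. Then $\Gamma_i$ is isomorphic to the colour group.

**Theorem 11.** *For every vocabulary, one CPT-term canonises all framed structures whose groups $\Gamma_i$ are A-groups. In particular, for every $q$, CPT canonises the $q$-bounded structures whose colour groups are A-groups.*

*Proof.* A *block* is the part of a relation that lies in one product $V_{i_1}\times\dots\times V_{i_r}$. There are polynomially many blocks, and they are ordered. A choice of frames for the classes involved maps a block to a set of tuples of numbers, its *image*. The choices that produce a given image form an orbit of the stabiliser of that image in the product of the corresponding groups $\Gamma_i$. This stabiliser is an A-group of polynomial order.

Start with the system that has the torsors $F_i$ and no arcs, and process the blocks in order. Prescribing an image for a block means adding its orbit as a new variable, with the projections as arcs. Prescribe the least image for which the system remains solvable, using Corollary 10. Such an image exists, because any solution of the current system provides one.

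At the end, the prescribed images and the groups $\Gamma_i$ describe an ordered structure. Every solution is an isomorphism onto it. ∎

For binary relations we can do better, because they introduce only quotients of the colour groups.

**Theorem 12.** *For every vocabulary of arity at most 2, CPT canonises the 7-bounded structures.*

*Proof.* It suffices to test in CPT whether a 7-bounded structure $A$ is isomorphic to a given ordered structure $A'$. Indeed, we can then process the blocks in order. Each block has boundedly many possible images. We choose the least one for which $A$, with all later blocks deleted, is isomorphic to the ordered structure built so far.

For the test, we maintain ordered partitions $(V_i)$ of $A$ and $(V_i')$ of $A'$ such that every isomorphism maps $V_i$ onto $V_i'$. We start with the colour classes. We reject if the numbers of classes differ or if one of the sets of maps below is empty.

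Let $D_i$ be the set of isomorphisms $A[V_i]\to A'[V_i']$. It is a torsor for $\Gamma_i:=\operatorname{Aut}(A'[V_i'])$. For $i\ne j$, let $R_{ij}\subseteq D_i\times D_j$ consist of the pairs that combine to an isomorphism on $V_i\cup V_j$. It is an orbit of a subgroup $\Delta\le\Gamma_i\times\Gamma_j$. Since the vocabulary is binary, the isomorphisms $A\to A'$ are exactly the families that satisfy all $R_{ij}$.

Put $N:=(\Delta\cap\Gamma_i)\times(\Delta\cap\Gamma_j)$, which is normal in $\Delta$. The $N$-orbits on $R_{ij}$ are product sets with pairwise disjoint projections to either side. So each element of a projection of $R_{ij}$ determines an element of the torsor $R_{ij}/N$, and it does so equivariantly. A pair is in $R_{ij}$ exactly when its two entries determine the same element.

Restrict each $D_i$ to the intersection of the projections of all $R_{ij}$. Add each $R_{ij}/N$ as a variable, with arcs from $i$ and $j$. The solutions of this system correspond to the isomorphisms, and all its groups have order at most $7!$. Apply Lemma 8, and reject if it finds no solution. Otherwise we obtain a stable system, whose data we again denote by $D_i$ and $\Gamma_i$.

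If every $\Gamma_i$ is transitive on $V_i'$, then these groups are tame by Lemma 6. The remaining groups are quotients of them, so they are tame too. By Theorem 9 we may accept.

If some $\Gamma_i$ is intransitive, then for each of its orbits $O$ the set $f^{-1}(O)$ is the same for all $f\in D_i$. Every isomorphism maps this set onto $O$. We refine both partitions accordingly and start again. This happens fewer than $|A|$ times. ∎

## 6 Twisted Structures

Fix a prime $p$, a power $\ell>1$ of $p$, and $n\ge7$. Let $T$ be the standard triangulation of the 3-torus with vertex set $(\mathbb Z/n)^3$. Its simplices are the sequences $(v_0,\dots,v_k)$ in which $v_i-v_0$ is the characteristic vector of a set $J_i$, where $\emptyset\subsetneq J_1\subsetneq\dots\subsetneq J_k\subseteq[3]$.

Let $C^k$ be the space of $\mathbb F_p$-valued $k$-cochains, with coboundary $\delta$, and let $K:=\delta C^1$. Since $H^3(T;\mathbb F_p)\ne0$, we can fix $t\in C^3\setminus\delta C^2$. For 0-cochains $\varphi,\psi$ we use the cup products
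$$(\varphi\cup\delta\psi)(v_0,v_1)=\varphi(v_0)\,\delta\psi(v_0,v_1),\qquad(\delta\varphi\cup\delta\psi)(v_0,v_1,v_2)=\delta\varphi(v_0,v_1)\,\delta\psi(v_1,v_2).$$
They satisfy $\delta\varphi\cup\delta\psi=\delta(\varphi\cup\delta\psi)\in K$.

Let $H$ be the group of triples $(\varphi,\psi,\gamma)$, where $\varphi,\psi$ are $\mathbb Z/\ell$-valued 0-cochains and $\gamma\in K$. Its product is
$$(\varphi,\psi,\gamma)(\varphi',\psi',\gamma')=(\varphi+\varphi',\ \psi+\psi',\ \gamma+\gamma'+\delta\varphi'\cup\delta\psi),\tag{$\star$}$$
with the cup product taken modulo $p$. We view $K$ as a central subgroup of $H$.

For an object $x$ on which $K$ acts, let $E(x)$ be the set of edges $e$ such that $\delta1_e$ moves $x$. Let $S(x)\subseteq\mathbb Z/n$ be the set of all coordinates of endpoints of these edges. Both sets are constant on $K$-orbits. An index $j\in\mathbb Z/n$ is *good* for $x$ if $j\notin S(x)$. The next lemma adapts the commutator argument of [14].

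**Lemma 13.** *There is an absolute constant $c_0$ such that, if $H$ acts on a set of size at most $N$, then $|S(x)|\le c_0\log N$ for all its elements $x$.*

### Twists

For $j\in\mathbb Z/n$, let $T_j$ be the subcomplex induced on the vertices that have no coordinate equal to $j$. Every intersection of one or more of the $T_j$ is a disjoint union of triangulated boxes, so it has no cohomology in positive degrees. We can therefore choose

- $\gamma_j\in C^2$ with $\delta\gamma_j=t$ on $T_j$, and
- $\kappa_{ij}\in K$ with $\kappa_{ij}=\gamma_i-\gamma_j$ on $T_i\cap T_j$.

**Lemma 14.** *If $i,j,k$ are good for $x$, then $\kappa_{jk}\kappa_{ij}x=\kappa_{ik}x$. In particular, $\kappa_{ii}x=x$.*

Let $K$ act by automorphisms on a binary structure $B$. We call $B$ *narrow* if $|S(x)|<n/3$ for all vertices $x$. Any three vertices then have a common good index. A structure $B'$ is a *twist* of $B$ if there are maps $\theta_j$ into $B'$, each defined on the vertices for which $j$ is good, with the following properties.

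- **(T1)** Each $\theta_j$ is injective and preserves all relations and their complements.
- **(T2)** If $i$ and $j$ are good for $x$, then $\theta_i(x)=\theta_j(\kappa_{ij}x)$.
- **(T3)** Every vertex of $B'$ is in the image of some $\theta_j$.

The next two lemmas say that a twist is invisible to DeepWL and survives its instructions.

**Lemma 15.** *If $B'$ is a twist of a narrow structure $B$, then $B$ and $B'$ have the same algebraic sketch, and each $\theta_j$ preserves the colours of pairs.*

**Lemma 16.** *If $B'$ is a twist of a narrow structure $B$ and the same instruction is applied to both, then the result on $B'$ is a twist of the result on $B$.*

### Local Families

A *local family* consists of coloured structures $A^s$, for $s\in C^3$, with the same points and the same preorder, together with two actions. The group $H$ acts on $A^0$ by automorphisms. The group $C^2$ acts on the points, agrees with $H$ on $K$, and each $\gamma\in C^2$ is an isomorphism $A^s\to A^{s+\delta\gamma}$.

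We further require that every point or tuple $x$ is either fixed by $C^2$ and present in all $A^s$, or has a *base simplex* $\sigma$. The base simplex is the same throughout the $C^2$-orbit of $x$ and satisfies the following.

- **(L1)** The image $\gamma x$ depends only on the restriction of $\gamma$ to $\sigma$.
- **(L2)** Whether $x$ is present in $A^s$ depends only on the restriction of $s$ to $\sigma$.
- **(L3)** Every vertex of $\sigma$ is an endpoint of an edge in $E(x)$.

**Theorem 17.** *There is an absolute constant $\varepsilon>0$ with the following property. For every local family, a DeepWL-algorithm that halts on $I(A^0)$ within $2^{\varepsilon n}$ steps reads the same sketches, and gives the same output, on $I(A^t)$. The same holds for the incidence graphs.*

*Proof.* We first show that $\theta_j(x):=\gamma_jx$ makes $I(A^t)$ a twist of $I(A^0)$. Vertices fixed by $C^2$ need no attention, so let $x$ have base simplex $\sigma$. By (L1) and (L3), $j$ is good for $x$ exactly when $\sigma\subseteq T_j$. In that case $\delta\gamma_j=t$ on $\sigma$, so $\gamma_jx$ is present in $A^t$ by (L2).

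Property (T1) holds because $\gamma_j$ permutes the points within their classes and acts entrywise on tuples. Property (T2) follows from (L1). For (T3), given a vertex $y$ of $I(A^t)$, choose $T_j$ containing its base simplex. Then $(-\gamma_j)y$ is present in $A^0$ by (L2). The same maps work for the incidence graphs.

The group $H$ acts on every cloud of the run on $I(A^0)$, and each cloud has at most $2^{\varepsilon n}$ vertices. For $\varepsilon<1/(3c_0)$, all these clouds are narrow by Lemma 13. By induction, Lemmas 15 and 16 show that the two runs read the same sketches and execute the same instructions, and that the second cloud remains a twist of the first. ∎

**Corollary 18.** *Let $\mathcal C$ be a class of $q$-bounded structures. Suppose that, for all large $n$, it contains non-isomorphic members $A_n^0,A_n^t$ of a local family, with $cn^3$ points for a constant $c$, where $A_n^0$ is computable in time polynomial in $n$. Then CPT neither captures polynomial time nor defines isomorphism on $\mathcal C$. The same holds for a class containing their incidence graphs, if these are non-isomorphic.*

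*Proof.* The property of being isomorphic to some $A^0_n$ is decidable in polynomial time by [7], and it fails for $A_n^t$. Suppose that it were CPT-definable on $\mathcal C$. By Theorem 2, a polynomial-time DeepWL-algorithm would accept all $I(A_n^0)$ and reject all $I(A_n^t)$. This contradicts Theorem 17 for large $n$.

A CPT isomorphism test would define the property, since CPT can construct an ordered copy of $A_n^0$. The argument for incidence graphs is identical. ∎

## 7 The Classification

We construct two local families. The first works for every group that is not an A-group.

**Lemma 19.** *If $\Gamma\le S_q$ is not an A-group, then the $\Gamma$-coloured structures of some vocabulary satisfy the hypothesis of Corollary 18.*

*Proof.* Let $Q$ be a non-abelian Sylow $p$-subgroup of $\Gamma$, and let $\ell:=|Q|$. Choose $a\in Q$ whose image in $Q/Z(Q)$ is central of order $p$. Choose $b\in Q$ that does not commute with $a$, and define $c$ by $ba=abc$. Then $c\in Z(Q)$. Also $c$ has order $p$, because $a^p$ is central in $Q$.

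Let $\Xi$ consist of the triangles of $T$ and of two indices $(v,1),(v,2)$ for each vertex $v$. For $\mathbb Z/\ell$-valued $\varphi,\psi$ and arbitrary $\gamma\in C^2$, define $g=g(\varphi,\psi,\gamma)\in\Gamma^\Xi$ by
$$g_{v,1}=a^{\varphi(v)},\qquad g_{v,2}=b^{\psi(v)},\qquad g_\sigma=a^{\delta\varphi(v_0,v_1)}\,b^{\delta\psi(v_1,v_2)}\,c^{\gamma(\sigma)}\quad\text{for }\sigma=(v_0,v_1,v_2).$$
Since $b^\beta a^\alpha=a^\alpha b^\beta c^{\alpha\beta}$, these elements multiply according to $(\star)$. The value $\gamma(\sigma)$ is determined by $g_\sigma$ and the components of $g$ at the vertices of $\sigma$.

The structure $A^s$ has the colour classes $\{\xi\}\times[q]$ for $\xi\in\Xi$, in a fixed order. We represent $h\in\Gamma$ at $\xi$ by the tuple $((\xi,h(1)),\dots,(\xi,h(q)))$. A first relation contains all these tuples. It makes every colour group equal to $\Gamma$.

A tetrahedron $\tau$ involves twelve indices: four triangles and eight vertex indices. For every $\tau$ and all $\varphi,\psi,\gamma$ with $\delta\gamma(\tau)=s(\tau)$, a second relation contains the concatenation of the tuples that represent $g(\varphi,\psi,\gamma)$ at these twelve indices.

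The cup product in $(\star)$ is a coboundary. Hence $g(\varphi,\psi,\gamma)$ is an isomorphism $A^s\to A^{s+\delta\gamma}$, and this gives the two actions.

The base simplices are as follows. In the class of a triangle $\sigma$, the points moved by $c$ and the tuples of the first relation have base $\sigma$. The tuples of the second relation over $\tau$ have base $\tau$. Everything else is fixed by $C^2$. Conditions (L1) and (L2) are immediate. Condition (L3) holds because $E(x)$ consists of all edges of the base simplex.

An isomorphism $A^0\to A^t$ would act on the classes by some $g\in\Gamma^\Xi$. For each $\tau$, it maps the tuple representing the identity to a tuple of $A^t$. So $g$ agrees on $\tau$ with some $g(\varphi_\tau,\psi_\tau,\gamma_\tau)$ for which $\delta\gamma_\tau(\tau)=t(\tau)$. The values $\gamma_\tau(\sigma)$ are determined by $g$, so they combine to one cochain $\gamma$ with $\delta\gamma=t$. This contradicts the choice of $t$. ∎

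The second family uses the dihedral group of order 8 in its two actions on four points.

**Lemma 20.** *The 4-bounded structures with one binary and one ternary relation besides $\preceq$ satisfy the hypothesis of Corollary 18. The incidence graphs of the witnesses are 8-bounded and non-isomorphic.*

*Proof.* Let $p=\ell=2$. Every triangle and every tetrahedron $\xi$ gets a *cell*, consisting of two colour classes $U_\xi,U'_\xi$ that are copies of $\mathbb F_2^2$. The binary relation contains the pairs $((u,w),(u',w'))\in U_\xi\times U'_\xi$ with $w+w'=uu'$. Each cell is then a cycle of length 8. Its automorphisms that preserve both classes are the eight maps
$$h(\alpha,\beta,\gamma)\colon\quad(u,w)\mapsto(u+\alpha,\ w+\beta u+\gamma),\qquad(u',w')\mapsto(u'+\beta,\ w'+\alpha u'+\gamma+\alpha\beta).$$
They satisfy $h(\alpha,\beta,\gamma)h(\alpha',\beta',\gamma')=h(\alpha+\alpha',\beta+\beta',\gamma+\gamma'+\alpha'\beta)$.

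Denote the faces of a tetrahedron $\tau=(v_0,v_1,v_2,v_3)$ by $012,013,023,123$. For every $\tau$, the ternary relation of $A^s$ contains

- the triples in $U_{012}\times U_{013}\times U_\tau$ with equal first coordinates and second coordinates summing to $0$, and
- the triples in $U'_{023}\times U'_{123}\times U'_\tau$ with equal first coordinates and second coordinates summing to $s(\tau)$.

Substitution shows that a family $(h(\alpha_\xi,\beta_\xi,\gamma_\xi))_\xi$ maps $A^s$ to $A^{s'}$ exactly when, for all $\tau$,
$$\alpha_{012}=\alpha_{013}=\alpha_\tau,\qquad\beta_{012}+\beta_{013}+\beta_\tau=0,\qquad\gamma_{012}+\gamma_{013}+\gamma_\tau=0,$$
$$\beta_{023}=\beta_{123}=\beta_\tau,\qquad\alpha_{023}+\alpha_{123}+\alpha_\tau=0,\qquad\gamma_{023}+\gamma_{123}+\gamma_\tau=s(\tau)+s'(\tau).$$
Adding the two equations for $\gamma$ gives $\delta\gamma=s+s'$. Hence $A^0\not\cong A^t$.

Let $(\varphi,\psi,\gamma)$, with $\gamma\in C^2$, act on the cells as follows:

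- on the cell of $\sigma=(v_0,v_1,v_2)$ by $h(\delta\varphi(v_0,v_1),\ \delta\psi(v_1,v_2),\ \gamma(\sigma))$;
- on the cell of $\tau$ by $h(\delta\varphi(v_0,v_1),\ \delta\psi(v_2,v_3),\ \gamma(012)+\gamma(013))$.

The six equations then hold with $s'=s+\delta\gamma$. The maps compose according to $(\star)$. On the cell of $\tau$ this uses $\delta\psi(v_1,v_2)+\delta\psi(v_1,v_3)=\delta\psi(v_2,v_3)$.

Points and pairs in the cell of $\xi$ have base $\xi$, and triples over $\tau$ have base $\tau$. Conditions (L1) and (L2) are immediate. If $x$ lies in the cell of a triangle, then $E(x)$ consists of the three edges of that triangle. If $x$ has base $\tau$, then it has an entry in, or is a point of, the cell of $\tau$. So $E(x)$ contains $v_0v_2$, $v_1v_2$, $v_0v_3$ and $v_1v_3$. This gives (L3).

Each cell has eight pairs, and each $\tau$ has eight triples of either kind. So the incidence graphs are 8-bounded. The entries of a tuple lie in distinct classes, so an isomorphism of the incidence graphs would restrict to an isomorphism $A^0\to A^t$. ∎

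Adding the relation "same first coordinate" to each class makes all colour groups dihedral of order 8 and does not affect the proof. So the theorem of [12] on ternary structures cannot be extended to even dihedral groups.

**Theorem 21.** *Let $r\ge2$. CPT captures polynomial time on the $q$-bounded structures of every vocabulary of arity at most $r$ if and only if $q\le3$, or $r=2$ and $q\le7$. In these cases it canonises the structures. For $q=8$ it already fails on graphs.*

*Proof.* Since $S_3$ is an A-group, Theorem 11 covers $q\le3$. Theorem 12 covers $r=2$ and $q\le7$. In all other cases $r\ge3$ and $q\ge4$, or $q\ge8$. There Lemma 20 and Corollary 18 apply. ∎

**Theorem 22.** *For $\Gamma\le S_q$, the following are equivalent.*

1. *All Sylow subgroups of $\Gamma$ are abelian.*
2. *For every vocabulary, CPT canonises the $\Gamma$-coloured structures.*
3. *For every vocabulary, CPT captures polynomial time on the $\Gamma$-coloured structures.*
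4. *For every vocabulary, CPT defines isomorphism of $\Gamma$-coloured structures.*

*Proof.* By Theorem 11, (1) implies (2), and (2) implies (3) and (4). If (1) fails, then (3) and (4) fail by Lemma 19 and Corollary 18. ∎

Theorem 17 and Lemma 20 also give a quantitative statement.

**Corollary 23.** *For infinitely many $N$, there are non-isomorphic 8-bounded graphs with $N$ vertices that no DeepWL-algorithm distinguishes in fewer than $2^{\Omega(N^{1/3})}$ steps.*

## 8 Concluding Remarks

On bounded colour classes, the boundary of CPT is neither commutativity nor solvability. It is drawn by the Sylow subgroups. If they are abelian, it suffices to fix one labelling modulo a centraliser and solve an abelian system. If one of them is not, its commutators can hide a global obstruction from every choiceless polynomial-time algorithm.

The classifications by size and arity, and by group, are complete. We have not determined the least arity at which a given non-A-group becomes hard; Lemma 19 uses arity $12q$. We also make no claim that the exponent $1/3$ is optimal.

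# Appendix

## A Proofs Deferred from Section 3

**Proof of Lemma 4.** Suppose that $N$ does not contain $P$. Since $[N,P]\le N\cap P$, the group $N$ centralises the non-trivial group $P/(N\cap P)$. It therefore centralises a chief factor inside $P$, so $N\le P$. The chief factors of $\Gamma/N$ inside $P/N$ are chief factors of $\Gamma$ inside $P$, which proves the second assertion. Finally, every minimal normal subgroup lies in $P$ and has centraliser $P$. This determines $p$ and $P$. ∎

**Proof of Lemma 5.** Let $M_1\ne M_2$ be minimal normal subgroups. As $\Gamma$ does not split, there is a third one $M_3\le M_1\times M_2$. It centralises $M_1$ and $M_2$, so it is abelian. Its projections to $M_1$ and $M_2$ are injective and $\Gamma$-equivariant, and they are onto by minimality. If instead $\Gamma$ is monolithic, its minimal normal subgroup is abelian by assumption. This proves the first assertion.

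Now assume that the Sylow $p$-subgroups are abelian. Let $C$ be the common centraliser of the minimal normal subgroups. They all lie in $Z(C)$. By Lemma 3, the normal subgroup $[C,C]$ contains none of them, so $C$ is abelian. The $p'$-part of $C$ contains none of them either, so $C$ is a $p$-group.

A Sylow $p$-subgroup of $\Gamma$ contains the minimal normal subgroups and is abelian, so it lies in $C$. Thus $p\nmid|\Gamma/C|$. Put $\Omega_i:=\{x\in C\mid x^{p^i}=1\}$. By Maschke's theorem, $\Omega_1$ is a direct product of minimal normal subgroups of $\Gamma$. The map $x\mapsto x^{p^i}$ embeds $\Omega_{i+1}/\Omega_i$ equivariantly in $\Omega_1$. So every chief factor inside $C$ is $\Gamma$-isomorphic to a minimal normal subgroup, and hence has centraliser $C$. ∎

**Proof of Lemma 6.** For A-groups, apply Lemma 5 to each quotient.

Let $\Gamma\le S_d$ be transitive with $d\le7$. Suppose that a non-trivial quotient $Q=\Gamma/N$ is not pure, is not monolithic, and does not split. By Lemma 5, $Q$ has at least two minimal normal subgroups, they are isomorphic $p$-groups, and a Sylow $p$-subgroup $S$ of $Q$ is non-abelian. The Sylow subgroups of $S_7$ for odd primes are abelian, so $p=2$.

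Each minimal normal subgroup of $Q$ meets $Z(S)$ non-trivially, so $|Z(S)|\ge4$. Non-abelian groups of order 8 have a centre of order 2, so $|S|\ge16$. Since $16$ is the 2-part of $7!$, it follows that $|N|$ is odd, that $d\in\{6,7\}$, and that $\Gamma$ contains a Sylow 2-subgroup of $S_7$. In particular, $\Gamma$ contains a transposition.

The relation "$i=j$ or $(i\,j)\in\Gamma$" is a $\Gamma$-invariant equivalence relation. Its classes have a common size $b>1$ that divides $d$.

- If $b=d$, then $\Gamma$ is $S_6$ or $S_7$.
- If $b=3$, then $\Gamma\le S_3\wr S_2$. This is impossible, because $16\nmid72$.
- If $b=2$, then $\Gamma\le S_2\wr S_3\cong S_4\times\mathbb Z_2$. Equality holds, because $16$ and $3$ divide $|\Gamma|$.

None of the remaining groups has a non-trivial normal subgroup of odd order, so $Q=\Gamma$. But $S_6$ and $S_7$ are monolithic, and $S_4\times\mathbb Z_2$ has minimal normal subgroups of orders 4 and 2. This is a contradiction. ∎

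## B Proofs Deferred from Section 4

**Proof of Lemma 7.** We write the groups additively. Let $1,\dots,m$ be the variables, and let $\ell$ be the largest exponent of a group $\Gamma_v$. For $x\in\prod_vD_v$ and an arc $e=(u,v)$, let $d(x)_e\in\Gamma_v$ be the element that moves $x_v$ to $f_e(x_u)$. Then $d(g+x)=\partial g+d(x)$, where $(\partial g)_e:=\pi_e(g_u)-g_v$.

So the system is solvable if and only if $d(x)\in\operatorname{im}\partial$ for one, and hence every, $x$. Equivalently, $\lambda(d(x))=0$ for every homomorphism $\lambda$ to $\mathbb Z/\ell$ that vanishes on $\operatorname{im}\partial$. Generators of the group of these $\lambda$ are computed in polynomial time from ordered data. For each generator $\lambda=(\lambda_e)_e$, it remains to evaluate the constant function $x\mapsto\sum_e\lambda_e(d(x)_e)$.

We use ordered decision diagrams [4], coded as hereditarily finite sets. For $F\colon D_1\times\dots\times D_i\to\mathbb Z/\ell$, let $\langle F\rangle$ be the value of $F$ if $i=0$. Otherwise let
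$$\langle F\rangle:=\{(x,\langle F(\cdot,x)\rangle)\mid x\in D_i\}.$$

Call $F$ *affine* if $F(g+x)=\mu(g)+F(x)$ for a homomorphism $\mu$. Fixing the last arguments of an affine function in different ways gives affine functions with the same linear part. These differ by constants. So $\langle F\rangle$ has at most $\ell$ subcodes on each level, and its transitive closure has polynomial size.

Each summand $\lambda_e(d(x)_e)$ is affine and depends on at most two variables, so its code can be built directly. For affine $F$ and $F'$, we obtain $\langle F+F'\rangle$ level by level, by computing the code of the sum for each of the at most $\ell^2$ pairs of subcodes. We add the summands in the order of the arcs. All partial sums are affine, so their codes stay small. The final code contains a single value on level 0, which is the desired constant. ∎

**Proof of Lemma 8.** We maintain cosets $X_v\subseteq D_v$ that contain the values of all solutions, starting with $X_v=D_v$. If one of them becomes empty, we report that there is no solution.

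Images and non-empty preimages of cosets under $f_e$ are cosets. We repeatedly intersect $X_v$ with $f_e(X_u)$, and $X_u$ with $f_e^{-1}(X_v)$, until $f_e(X_u)=X_v$ for all arcs. The cosets and their stabilisers then form a surjective system, which we again write as $(D_v,\Gamma_v)$. Its groups are subgroups of the original ones, so they still satisfy the hypothesis.

Next we list the guards and the groups $L_w$, which are ordered data. For groups of bounded order this is trivial. In an A-group, Lemma 5 shows that a guard $(v,C,0)$ has a non-abelian minimal normal subgroup in $\Gamma_v/C$. Then $C$ is the centraliser of this chief factor. By the Jordan–Hölder theorem, all guards at $v$ can therefore be read off one chief series.

We decide as follows whether $h$ survives at $w=(v,C,p)$. The arcs of the test system induce bijections between the sets $D_{v'}/C'$ of the guards $w'=(v',C',p)$ in the component of $w$. We transport $h$ along these bijections in both directions. If some guard receives two different orbits, then $h$ does not survive. Otherwise each $w'$ receives one orbit $h_{w'}$. The $L_{w'}$-orbits inside $h_{w'}$ form a torsor for $C'/L_{w'}$, which is an abelian $p$-group, or trivial if $p=0$. The orbit $h$ survives exactly when the system of these torsors is solvable. Lemma 7 decides this. All orbits $h$ are treated in parallel.

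The values at $w$ of the solutions of the component form a coset, if there are any. So the union of the surviving orbits is a coset in $D_v$ or empty. It contains $x_v$ for every solution $x$ of the original system, because $x$ induces a solution of the test system. If this union is a proper subset of $D_v$ for some guard, we restrict $X_v$ to it for the first such guard and repeat.

Every proper restriction at least halves one of the cosets, so the process ends after polynomially many rounds. ∎

## C Proofs Deferred from Section 6

**Proof of Lemma 13.** The complex $T$ has bounded degree. So we can greedily choose $m=\Omega(|E(x)|)$ edges $e_i=(u_i,u_i')$ in $E(x)$ such that no endpoint of one is equal or adjacent to an endpoint of another. For $\varphi=\sum_i\varphi_i1_{u_i}$ and $\psi=\sum_i\psi_i1_{u_i'}$ we have $\varphi\cup\delta\psi=\sum_i\varphi_i\psi_i1_{e_i}$. By $(\star)$, the commutator of $(\varphi,0,0)$ and $(0,\psi,0)$ is therefore $\pm\sum_i\varphi_i\psi_i\,\delta1_{e_i}$.

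The stabiliser $H_x$ has index at most $N$. The vectors $(\varphi_i)_i$ with $(\varphi,0,0)\in H_x$, taken modulo $p$, thus form a subspace $\Phi\le\mathbb F_p^m$ of codimension at most $\log N$. Define $\Psi$ in the same way from the elements $(0,\psi,0)$.

No $\delta1_{e_i}$ lies in $K\cap H_x$. A random linear form on $K$ that vanishes on $K\cap H_x$ is non-zero on each $\delta1_{e_i}$ with probability $1-1/p$. So some such form $\lambda$ is non-zero on at least $m/2$ of them.

The bilinear form $\sum_i\lambda(\delta1_{e_i})\varphi_i\psi_i$ then has rank at least $m/2$. It vanishes on $\Phi\times\Psi$, because $H_x$ is closed under commutators. Its rank is therefore at most $2\log N$. Hence $m\le4\log N$, and $|S(x)|\le6|E(x)|=O(\log N)$. ∎

**Proof of Lemma 14.** Let $Y:=T_i\cap T_j\cap T_k$. It contains all edges of $E(x)$. Write $\kappa_{ij}+\kappa_{jk}-\kappa_{ik}=\delta\eta$. The left-hand side vanishes on $Y$, and $H^1(Y;\mathbb F_p)=0$. So there is a 0-cochain $\varphi$ such that $\eta-\delta\varphi$ vanishes on $Y$. Then $\delta\eta=\delta(\eta-\delta\varphi)$ is a linear combination of cochains $\delta1_e$ with $e\notin E(x)$, and these all fix $x$. For the last assertion take $i=j=k$. ∎

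**Proof of Lemma 15.** Let $Z$ be a $K$-orbit of $B$. By (T2), the set $Z':=\theta_j(Z)$ does not depend on the choice of a good index $j$. By (T1), (T3) and narrowness, the sets $Z'$ partition $B'$. Moreover, every pair of vertices of $B'$ has the form $(\theta_jx,\theta_jy)$.

Let $\chi_r$ denote the refinement history of a pair after $r$ rounds. We show by induction that $\chi_r(\theta_jx,\theta_jy)=\chi_r(x,y)$ whenever $j$ is good for $x$ and $y$. For $r=0$ this is (T1).

The next round records the multiset of all $(\chi_r(\theta_jx,z'),\chi_r(z',\theta_jy))$ with $z'\in B'$. Consider the contribution of one part $Z'$. Choose $k$ good for $x$, $y$ and $Z$, and put $\kappa:=\kappa_{jk}$. Then $(\theta_jx,\theta_jy)=(\theta_k\kappa x,\theta_k\kappa y)$, and $\theta_k$ maps $Z$ bijectively onto $Z'$. By induction, the contribution of $Z'$ equals the contribution of $Z$ to the multiset of $(\kappa x,\kappa y)$. This in turn equals the contribution of $Z$ to the multiset of $(x,y)$, because $\kappa$ is an automorphism that preserves $Z$. Summing over $Z$ completes the induction.

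So the same histories occur in both structures. They determine the names of the colours, the relations containing each colour, and the intersection numbers. ∎

**Proof of Lemma 16.** By Lemma 15, the maps $\theta_j$ preserve every union of colours. This settles $\mathtt{create}$ and $\mathtt{forget}$.

For $\mathtt{addPair}(X)$, a new vertex $(x,y)$ has $S((x,y))=S(x)\cup S(y)$. We put $\theta_j((x,y)):=(\theta_jx,\theta_jy)$. Properties (T1) and (T2) are inherited. Property (T3) holds because every pair of $B'$ in $X$ is the image, under one $\theta_j$, of a pair of $B$ in $X$.

For $\mathtt{contract}(X)$, regard the uncontracted vertices as singleton classes. Lying in a common strongly connected component is a union of colours determined by the sketch [8, Lemma 4]. So the maps $\theta_j$ preserve both the equivalence relation and the property of being contracted. For a class $Q$ and $x\in Q$ we have $S(Q)\subseteq S(x)$. The inclusion may be strict, so we must also define images for indices that are good for $Q$ but for none of its members.

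Let $j$ be good for $Q$. Choose $x_0\in Q$ and an index $i_0$ good for $x_0$. Let $\tilde\theta_j(Q)$ be the class of $\theta_{i_0}(\kappa_{ji_0}x_0)$. We claim that, whenever $i$ is good for a vertex $x$,
$$\theta_i(x)\in\tilde\theta_j(Q)\iff x\in\kappa_{ji}Q.\tag{$*$}$$

To prove this, choose $k$ good for $x$ and $x_0$. By (T2), we have $\theta_i(x)=\theta_k(\kappa_{ik}x)$ and $\theta_{i_0}(\kappa_{ji_0}x_0)=\theta_k(\kappa_{i_0k}\kappa_{ji_0}x_0)$. Lemma 14, applied to $Q$, gives $\kappa_{i_0k}\kappa_{ji_0}Q=\kappa_{jk}Q$. So the left-hand side of $(*)$ is equivalent to $\kappa_{ik}x\in\kappa_{jk}Q$. If this condition or the right-hand side of $(*)$ holds, then the class of $x$ is a $K$-translate of $Q$, and so $i$ is good for $Q$. Lemma 14 then gives $\kappa_{jk}Q=\kappa_{ik}\kappa_{ji}Q$, which makes the two conditions equivalent. This proves $(*)$.

It remains to check the three properties.

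For (T3), take $j=i$ in $(*)$. It shows that $\theta_i(x)$ lies in the image under $\tilde\theta_i$ of the class of $x$.

For (T2), let $j$ and $j'$ be good for $Q$. Then $\kappa_{j'i_0}\kappa_{jj'}Q=\kappa_{ji_0}Q$. So by $(*)$, the classes $\tilde\theta_j(Q)$ and $\tilde\theta_{j'}(\kappa_{jj'}Q)$ both contain $\theta_{i_0}(\kappa_{ji_0}x_0)$.

For (T1), let $j$ be good for $Q_1$ and $Q_2$. By $(*)$, the pairs in $\tilde\theta_j(Q_1)\times\tilde\theta_j(Q_2)$ are exactly the pairs $(\theta_i\kappa_{ji}x_1,\theta_i\kappa_{ji}x_2)$ with $(x_1,x_2)\in Q_1\times Q_2$ and $i$ good for $x_1$ and $x_2$. Hence a relation meets $Q_1\times Q_2$ in $B$ if and only if it meets $\tilde\theta_j(Q_1)\times\tilde\theta_j(Q_2)$ in $B'$. Applied to equality, this gives injectivity. Applied to the other relations, it shows that the contracted relations and their complements are preserved. ∎
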